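# Decoupling on the space of lattices and the circle problem for almost all ellipses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every planar lattice, the error term in the circle problem is $O(R^{20/39+\varepsilon})$, for all radii and all centres. The exponent exceeds the one conjectured by Hardy by $1/78$. We also obtain the conjectured bound in $L^{28}$ mean over the radius. The proofs apply decoupling for moment curves on the space of lattices.

## 1. Introduction

We study the error term in the circle problem for a typical lattice. Let $\mathcal L$ be the space of lattices of covolume one in $\mathbb R^2$, with its $SL_2(\mathbb R)$-invariant probability measure, and put
$$P(R,\Lambda)=\sup_{c\in\mathbb R^2}\Big|\#\{m\in\Lambda:|m-c|\le R\}-\pi R^2\Big|.$$
The main results, proved in Section 6, are the following.

**Theorem 3.** *For almost every $\Lambda\in\mathcal L$ and every $\varepsilon>0$,*
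$$P(R,\Lambda)=O\big(R^{\frac{20}{39}+\varepsilon}\big)\quad\text{as }R\to\infty.$$

**Theorem 4.** *For almost every $\Lambda\in\mathcal L$ and every $\varepsilon>0$,*
$$\int_0^XP(R,\Lambda)^{28}\,dR=O\big(X^{15+\varepsilon}\big)\quad\text{as }X\to\infty.$$

After a linear change of variables, Theorem 3 counts the points of $\mathbb Z^2$ in all dilates and translates of almost any ellipse. It also bounds the remainder in Weyl's law on almost every flat two-dimensional torus. Hardy's conjecture predicts the exponent $1/2$, and Theorem 4 confirms this prediction in $L^{28}$ mean.

For an individual ellipse, Huxley [H03] obtained the exponent $131/208$. For $\mathbb Z^2$ and centre $0$, this was lowered by Li and Yang [L-Y], by Cen, Gao, Zhang and Zhang [CGZZ], and by Wang [W], who reached $293/470$. Numerically,
$$\frac{131}{208}=0.6298\ldots,\qquad \frac{293}{470}=0.6234\ldots,\qquad \frac{20}{39}=0.5128\ldots$$
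In the variable $R^2$, our exponent is $0.2564\ldots$ and Wang's is $0.3117\ldots$

For a fixed radius, the conjectured bound is known on average over the centre [K] or over the ellipse [P-T], [HIW]. Such averages give pointwise information along sparse sequences of radii. We know of no published bound, valid for all radii, that does better for almost every ellipse than the individual bounds above. For $\mathbb Z^2$, the large values method of Ivić [I], [HB] gives the conjectured order of the $p$-th moment for $p$ up to about $10$.

Theorem 3 falls short of the conjecture, and it applies to no specified lattice. In particular, it does not improve the bounds for $\mathbb Z^2$ or for the mean square of the zeta function.

Our starting point is the work of Bourgain and Watt [B-W]. They apply Hölder's inequality with a free exponent and estimate the resulting moment by decoupling. They gain from a perturbation that gives a cone extra curvature. Here the perturbations come from moving the lattice.

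Fix $w\in C_c^\infty(0,\infty)$ and a compact set $\Omega\subset\mathcal L$, and let $\Lambda^*$ denote the dual lattice. Poisson summation leads to the sums
$$S(\Lambda,x,y)=\sum_{m\in\Lambda}w\Big(\frac{|m|}H\Big)\,e\Big(x\cdot m+y\frac{|m|}{H}\Big),\qquad y\asymp T=RH.\tag{1.1}$$
Hardy's conjecture corresponds to $S\ll H^{3/2}$. We estimate the moments
$$M_p(H,T)=\frac1T\int_{T/2}^{4T}\int_\Omega\int_{\mathbb R^2/\Lambda^*}|S(\Lambda,x,y)|^p\,dx\,d\Lambda\,dy.\tag{1.2}$$
Taking the supremum over $x$ and $y$ costs a factor $TH^2$, so we need $p$ large. The argument has three parts.

First, small changes of $(\Lambda,x,y)$ alter the phase by $|m|$ times a trigonometric polynomial of degree two in $\arg m$. This permits decoupling for a curve of degree four, with critical exponent $20$, down to sectors of width $T^{-1/4}$. We iterate in small steps, following [P-S], [B-D] and the variable coefficient argument of [BHS].

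Secondly, on a narrow sector even a large shear is a small perturbation, and it preserves the measure on $\mathcal L$. Decoupling of degree three can therefore continue as far as width $T^{-1/2}$. Short vectors are controlled by a height function of the kind used in [EMM]. This gives Theorem 1.

Thirdly, for large $T$ we need $p>20$. Stationary phase in $\Lambda$ turns (1.2) into a spacing problem about critical points of functions on the hyperbolic plane. Nondegenerate critical points occupy little area. Degenerate ones satisfy extra inequalities, which permit decoupling of degree five or six. This gives Theorem 2. The device of bounding a count at a fine scale by one at a coarser scale is familiar from [R-S] and [Hu].

**Notation.** We write $e(x)=e^{2\pi ix}$ and identify $\mathbb R^2$ with $\mathbb C$. For $m=(m_1,m_2)$ we put $\theta=\theta(m)=\arg m$ and $\tau=m_2/m_1$. The parameter $H$ is large, and all other size parameters are at most $H^C$ for a fixed $C$. Implied constants may depend on $p,\varepsilon,C,\Omega$ and $w$, and are uniform for $w$ in a bounded subset of $C_c^\infty(0,\infty)$. The value of $\varepsilon$ may change from line to line.

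## 2. Decoupling for the moment curve

Let $2\le n\le6$, $p\ge2$ and $K\ge2$, and put
$$d_n=\min\Big(\frac{n(n+1)}2,\frac p2\Big).$$
For integers $|j|\le2K$, let $\Gamma_j$ be the arc $\{(t,t^2,\dots,t^n):|t-j/K|\le2/K\}$. We use the theorem of Bourgain, Demeter and Guth in the following form.

**Proposition 1.** *If $\widehat F_j$ is supported in the $K^{-n}$-neighbourhood of $\Gamma_j$ for each $j$, then*
$$\Big\|\sum_jF_j\Big\|_{L^p(\mathbb R^n)}^p\ll K^{\frac p2-d_n+\varepsilon}\Big(\sum_j\|F_j\|_{L^p(\mathbb R^n)}^2\Big)^{p/2}.\tag{2.1}$$

The case $p=n(n+1)$ is [BDG, Theorem 1.2]. See [GLYZ] for the formulation with Fourier supports in parallelepipeds of sides $K^{-1},\dots,K^{-n}$. The other cases follow by the usual interpolation with $p=2$ and $p=\infty$.

**Lemma 2.1.** *Suppose that*
$$F_j(v)=\sum_mb_{j,m}(v/K^n)\,e(v\cdot\xi_{j,m}),$$
*where the number of terms is at most a fixed power of $K$. Suppose that each $b_{j,m}$ is supported in the unit ball, with derivatives of every order $O(1)$, and that $\operatorname{dist}(\xi_{j,m},\Gamma_j)\ll K^{-n}$. Then (2.1) holds with $O(1)$ added on the right.*

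**Proof.** Cut off $\widehat b_{j,m}$ smoothly at radius $K^\varepsilon$. This changes $F_j$ in $L^p$ by less than any fixed power of $1/K$. The new Fourier supports lie within $O(K^{\varepsilon-n})$ of the arcs. Collect the $F_j$ into groups of $O(K^\varepsilon)$ consecutive terms. Apply Proposition 1 with $K^{1-\varepsilon}$ in place of $K$, and use the triangle inequality within each group. $\blacksquare$

## 3. Decoupling on the space of lattices

From now on $p\ge20$, so that $d_2=3$, $d_3=6$ and $d_4=10$. We take $K=H^\eta$ with $\eta>0$ small and fixed. Implied constants may depend on $\eta$, but the exponent in a factor $K^{O(1)}$ depends only on $p$.

Let $\alpha(\Lambda)=\max(1,1/\lambda_1)$, where $\lambda_1$ is the length of a shortest nonzero vector of $\Lambda$. We use three elementary facts.

- A disc of radius $r\ge1$ contains $O(r^2\alpha(\Lambda))$ points of $\Lambda$.
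- There are $O(1+r^2)$ primitive vectors of length at most $r$, and at most two of length less than $1$.
- The lattice $\Lambda^*$ is $\Lambda$ rotated through a right angle.

Put
$$D_\sigma=\operatorname{diag}(\sigma^{1/2},\sigma^{-1/2}),\qquad\alpha_\sigma(\Lambda)=\alpha(D_\sigma\Lambda).$$

**Lemma 3.1.** *Let $\sigma\le1/K$. For $|j|\le2K$, let $k_j$ be the rotation through $-j\sigma/K$, and put $A_j(\Lambda)=\alpha_{\sigma/K}(k_j\Lambda)$. Then*
$$A_j\ll K^{1/2}\alpha_\sigma,\qquad\sum_jA_j^2\ll\alpha_\sigma^2K\log K.\tag{3.1}$$
*If $h\in SL_2(\mathbb R)$ and $D_\sigma hD_\sigma^{-1}=I+O(1/K)$, then replacing $\Lambda$ by $h\Lambda$ changes $\alpha_\sigma$ and each $A_j$ by a bounded factor.*

**Proof.** We have $D_{\sigma/K}k_j=D_{1/K}B_jD_\sigma$, where $B_j=D_\sigma k_jD_\sigma^{-1}$ and its inverse are bounded. This proves the first and last assertions.

For nonzero $v\in D_\sigma\Lambda$,
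$$|D_{1/K}B_jv|^2\gg\frac{|v|^2}K+K\Big(v_2-v_1\frac{\tan(j\sigma/K)}\sigma\Big)^2.$$
The numbers $\sigma^{-1}\tan(j\sigma/K)$ are bounded and $1/K$-separated. Hence
$$\sum_j|D_{1/K}B_jv|^{-2}\ll K|v|^{-2}.$$
An image can have length less than $1$ only if $|v|\ll K^{1/2}$. The sum of $|v|^{-2}$ over such primitive vectors is $O(\alpha_\sigma^2+\log K)$, and (3.1) follows. $\blacksquare$

For Section 5 we need phases more general than those in (1.1). Given $y\in\mathbb R$ and $u=(u_1,u_2)\in\mathbb C^2$, put
$$\phi_{y,u}(m)=\frac{|m|}H\Big(y+\operatorname{Re}\big(u_1e^{-2i\theta}+u_2e^{-4i\theta}\big)\Big).$$
For a weight $a$ and $\omega=(\Lambda,x,y,u)$, put
$$S[a](\omega)=\sum_{m\in\Lambda}a(m)\,e\big(x\cdot m+\phi_{y,u}(m)\big).$$
The pair $(y,u)$ will range over a region of one of three types:

- **(I)** $|y|\asymp Y$ and $u=0$;
- **(II)** $|y|\asymp Y$, $|u_1|\ll U_1$ and $|u_2|\ll U_2$, where $1\le U_2\le U_1\le Y/K$;
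- **(III)** $|y|\ll Y$, $|u_1|\ll Y$ and $|u_2|\ll U_2$, where $1\le U_2\le Y$.

The measure $d\omega$ combines $d\Lambda$, Lebesgue measure on $\mathbb R^2/\Lambda^*$, and normalized Lebesgue measure on the region. Rotating $\Lambda$, $x$ and $a$ together leaves $S[a]$ unchanged, provided $u_1$ and $u_2$ are multiplied by suitable complex numbers of modulus one. This operation preserves $d\omega$.

Let $H^{-2}/K\le\sigma\le K^{-6}$, and write $\rho=|m|/H$. A *$\sigma$-weight* is a smooth function $a$, supported where $|\rho-1|\le K^{-6}$ and $|\theta|\le\sigma$, such that $\partial_\rho^i\partial_\theta^ja\ll K^{6i}\sigma^{-j}$ for all $i,j$. Define
$$\mathcal N(\sigma)=\sup_a\int_{\alpha_\sigma(\Lambda)\ll\sigma^{-1/2}}|S[a](\omega)|^p\,\alpha_\sigma(\Lambda)^{2-p}\,d\omega,\tag{3.2}$$
where the supremum is over $\sigma$-weights. The implied constants that define the region, the weights and the restriction on $\alpha_\sigma$ may be relaxed at each step below. This is harmless, since there are only $O(1/\eta)$ steps.

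A *deformation of degree $n$ at width $\sigma$* is a family of maps
$$\omega\longmapsto\omega_v=\big(h\Lambda,\ (h^{\mathsf T})^{-1}(x+\xi),\ y',\ u'\big)\qquad(v\in\mathbb R^n,\ |v|\le K^n).$$
Here $h\in SL_2(\mathbb R)$, $\xi\in\mathbb R^2$, $y'$ and $u'$ depend only on $(v,y,u)$, and we require the following.

**(a)** The map $(y,u)\mapsto(y',u')$ is injective, with Jacobian $\asymp1$. Uniformly in $v$, every region of the given type is mapped into a region of that type, and is contained in the image of one.

**(b)** $D_\sigma hD_\sigma^{-1}=I+O(K^{-7})$.

**(c)** For $m_1\asymp H$ and $|\tau|\le3\sigma$,
$$\xi\cdot m+\phi_{y',u'}(hm)-\phi_{y,u}(m)=\frac{m_1}H\sum_{i=1}^nv_i\Big(\frac\tau\sigma\Big)^i+O(1).$$

The error terms in (b) and (c) must obey the same bounds after any number of differentiations in $v/K^n$. For fixed $(v,y,u)$, the map preserves $dx\,d\Lambda$.

**Proposition 2.** *If there is a deformation of degree $n$ at width $\sigma$, then*
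$$\mathcal N(\sigma)\ll K^{p-d_n+\varepsilon}\mathcal N(\sigma/K)+1.\tag{3.3}$$
*Without this hypothesis, (3.3) holds with $d_n$ replaced by $0$.*

**Proof.** Choose a smooth $\psi$ supported in $[-1,1]$ whose integer translates sum to $1$, and put $a_j=a\,\psi(K\theta/\sigma-j)$. Let $\chi$ be smooth, supported in the unit ball of $\mathbb R^n$, and equal to $1$ near the origin. For fixed $\omega$, set
$$F_j(v)=\chi(v/K^n)\,S[a_j](\omega_v).$$
By (a), (b) and Lemma 3.1,
$$\int|S[a]|^p\alpha_\sigma^{2-p}\,d\omega\ll K^{-n^2}\int\Big\|\sum_jF_j\Big\|_p^p\,\alpha_\sigma^{2-p}\,d\omega,\tag{3.4}$$
with an enlarged domain on the right.

We check the hypotheses of Lemma 2.1. In the coordinates $\mu=(m_1/H,\,m_2/(\sigma H))$, the matrix $h$ acts as $D_\sigma hD_\sigma^{-1}$, and the derivatives of $a_j$ of order $k$ are $O(K^{6k})$. By (b), $a_j(hm)$ has bounded derivatives in $v/K^n$. It vanishes unless
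$$m_1/H=1+O(K^{-6}),\qquad|\tau/\sigma-j/K|\le2/K.$$
By (c), the term of $F_j$ indexed by $m\in\Lambda$ therefore has the required form. Its frequency is $(m_1/H)(\tau/\sigma,\dots,(\tau/\sigma)^n)$, which is within $O(K^{-6})$ of $\Gamma_j$. The restriction on $\alpha_\sigma$ bounds the number of terms by a fixed power of $H$.

Apply Lemma 2.1. By Hölder's inequality and (3.1),
$$\Big(\sum_j\|F_j\|_p^2\Big)^{p/2}\le\Big(\sum_jA_j^2\Big)^{\frac p2-1}\sum_jA_j^{2-p}\|F_j\|_p^p\ll K^{\frac p2-1+\varepsilon}\alpha_\sigma^{p-2}\sum_jA_j^{2-p}\|F_j\|_p^p.$$
The powers of $\alpha_\sigma$ cancel in (3.4). Changing variables back, and using Lemma 3.1 again, we bound (3.4) by a constant times
$$1+K^{p-d_n-1+\varepsilon}\sum_j\int|S[a_j]|^pA_j^{2-p}\,d\omega.$$
The rotation $k_j$ turns $a_j$ into a $(\sigma/K)$-weight and $A_j$ into $\alpha_{\sigma/K}$. Also $A_j\ll(\sigma/K)^{-1/2}$. Each of the $O(K)$ integrals is thus $O(\mathcal N(\sigma/K))$, which proves (3.3).

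For the last assertion, omit the deformation and use Cauchy's inequality in place of Lemma 2.1. $\blacksquare$

**Proposition 3.** *A deformation of degree $n$ at width $\sigma$ exists in each of the following cases:*

1. *$n\in\{5,6\}$ and $\sigma^nU_2\ge K^{11}$, for types (II) and (III);*
2. *$n\in\{2,3,4\}$ and $\sigma^nY\ge K^{11}$, for all three types;*
3. *$n=3$ and $\sigma^2Y\ge K^{11}$, for type (I).*

**Proof.** *Case 1.* The functions
$$1,\quad\cos\theta,\quad\sin\theta,\quad\cos2\theta,\quad\sin2\theta,\quad\cos4\theta,\quad\sin4\theta\tag{3.5}$$
form a basis of solutions of a constant coefficient differential equation of order seven. For each $1\le i\le n$, some linear combination $q_i$ of them therefore satisfies
$$|m|q_i(\theta)=m_1\big(\tau^i+O(\tau^7)\big).$$
Add $H^{-1}|m|\sum_iv_i\sigma^{-i}q_i(\theta)$ to the phase. This translates $x$, and it translates $y,u_1,u_2$ by $O(K^n\sigma^{-n})=O(U_2)$. Properties (a) and (b) hold with $h=I$. The error in (c) is linear in $v$ and is $O(K^n\sigma)=O(1)$.

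*Case 2.* For type (III), argue in the same way with the first five functions in (3.5). These realize every Taylor polynomial of degree four.

For types (I) and (II), take
$$h=\begin{pmatrix}e^s&b\\0&e^{-s}\end{pmatrix},\qquad y'=(1+\kappa)y,\qquad u'=u,\qquad\xi=y\nu/H,$$
with $\nu\in\mathbb R^2$. Divide the left side of (c) by $ym_1/H$. The quotient is a smooth function of $\tau$, $u/y$ and $(\nu,\kappa,s,b)$, and it vanishes when $(\nu,\kappa,s,b)=0$. At that point, for $u=0$, its derivatives in these five parameters are $\sec\theta$ times
$$\cos\theta,\quad\sin\theta,\quad1,\quad\cos2\theta,\quad\tfrac12\sin2\theta.$$
Their Taylor polynomials of degree four in $\tau$ are linearly independent.

Since $u/y\ll1/K$, the implicit function theorem applies uniformly. For small $z\in\mathbb R^n$ it gives $(\nu,\kappa,s,b)$ as smooth functions of $(z,u/y)$, vanishing at $z=0$, for which the quotient equals
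$$\sum_{i=1}^nz_i\tau^i+\tau^5E(\tau,z,u/y).$$
Here $E$ is smooth and vanishes at $z=0$.

Take $z_i=v_i\sigma^{-i}/y$, so that $|z|\ll K^n\sigma^{-n}/Y\le K^{-7}$. The error in (c) is $O(K^n\sigma^{5-n})=O(1)$. Property (b) holds because conjugation by $D_\sigma$ replaces $b$ by $\sigma b$. The same estimates hold for derivatives in $v/K^n$. Finally, $y'/y$ and $\partial y'/\partial y$ are both $1+O(K^{-7})$, which gives (a).

*Case 3.* Take
$$h=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad b=-\frac{2v_3}{y\sigma^3},\qquad y'=y+\frac{2v_2}{\sigma^2}.$$
Although $b$ may be large, both $\sigma b$ and $(y'-y)/y$ are $O(K^{-8})$. This gives (a) and (b).

Put $F(m)=|m|-m_1$. Then $F(m)=m_1q(\tau)$ with $q(\tau)=\tau^2/2+O(\tau^4)$, and
$$F(hm)=m_1(1+b\tau)\,q\Big(\frac{\tau}{1+b\tau}\Big).$$
Differentiating in $b$, we obtain
$$F(hm)-F(m)=-\tfrac12m_1b\tau^3\big(1+O(\sigma|b|+\sigma^2)\big).$$
It follows that
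$$\frac{y'F(hm)-yF(m)}H=\frac{m_1}H\Big(v_2\frac{\tau^2}{\sigma^2}+v_3\frac{\tau^3}{\sigma^3}\Big)+O(K^{-5}).$$
This remains valid for complex $|v|\le2K^3$, so Cauchy's estimates bound the derivatives of the error. The left side differs from $\phi_{y',0}(hm)-\phi_{y,0}(m)$ by a linear form in $m$. Choose $\xi$ to cancel that form and to supply the term $v_1m_2/(\sigma H)$. This proves (c). $\blacksquare$

The iteration will end with one of the following bounds.

**Lemma 3.2.** *If $\sigma\le H^{-2}$, then $\mathcal N(\sigma)\ll1$. If the region has type (I), with $H^2\le Y\le H^4$ and $L=(H^4/Y)^{1/3}$, then*
$$\mathcal N(\sigma)\ll K^{O(1)}L^{\frac{3p}2-1}\qquad\text{for }\ \frac{L^2}{KH^2}\le\sigma\le\frac{L^2}{H^2}.$$

**Proof.** By Parseval's identity in $x$ and Siegel's mean value formula,
$$\int|S[a]|^2\,d\omega=\int_{\mathbb R^2}|a|^2\ll H^2\sigma.\tag{3.6}$$
If $\sigma\le H^{-2}$, then $D_\sigma$ maps the support of $a$ into a bounded disc, so $S[a]\ll\alpha_\sigma$. Applying this bound to $p-2$ of the factors in (3.2) proves the first assertion.

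For the second assertion, it suffices in the same way to show that $S[a]\ll K^{O(1)}L^{3/2}\alpha_\sigma$. Poisson summation gives $S[a]=\sum_{\xi\in x+\Lambda^*}J(\xi)$, where
$$J(\xi)=H^2\sigma\int a(H\mu_1,H\sigma\mu_2)\,e\Big((H\xi_1+y)\mu_1+H\sigma\xi_2\mu_2+y\sigma^2\Phi(\mu)\Big)\,d\mu$$
and $\Phi(\mu)=\sigma^{-2}\big(\sqrt{\mu_1^2+\sigma^2\mu_2^2}-\mu_1\big)$.

On the support of the integrand, $\Phi$ has bounded derivatives and $\partial_2^2\Phi\asymp1$. The second derivative test gives
$$J(\xi)\ll H^2Y^{-1/2}=L^{3/2}.$$
Since $y\sigma^2\ll L$, integration by parts shows that $J$ decays rapidly outside the set $|(H\xi_1+y,H\sigma\xi_2)|\le K^7L$. As $H\sigma^{1/2}\ge LK^{-1/2}$, the matrix $D_\sigma^{-1}$ maps this set into a disc of radius $K^8$. It also maps $\Lambda^*$ to $(D_\sigma\Lambda)^*$. The set therefore contains $O(K^{16}\alpha_\sigma)$ points of $x+\Lambda^*$, and the other points contribute negligibly. $\blacksquare$

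## 4. Moment inequalities from decoupling

Divide $a(m)=w(|m|/H)$ smoothly into $O(K^{12})$ pieces, each of angular width and relative radial width at most $K^{-6}$. After a rotation and a change of $H$ by a bounded factor, each piece is a $K^{-6}$-weight. On $\Omega$ and its rotations we have $\alpha_{K^{-6}}\ll K^3$. Consequently
$$\int_{\Lambda\in\Omega}|S[a]|^p\,d\omega\ll K^{O(1)}\mathcal N(K^{-6}).\tag{4.1}$$

We now apply Proposition 2 repeatedly. Suppose that degree $n$ is available while $1/\sigma$ increases from $V$ to $V'$, except at a bounded number of steps. That part of the iteration then contributes
$$K^{O(1)}H^\varepsilon(V'/V)^{p-d_n}.$$
The factors $K^{11}$ in Proposition 3 cause only a bounded number of exceptional steps. We absorb $K^{O(1)}$ into $H^\varepsilon$ by choosing $\eta$ small.

**Theorem 1.** *Let $p\ge20$ and $T\ge H^2$, and put $L=\max(1,(H^4/T)^{1/3})$. Then*
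$$M_p(H,T)\ll H^{2p+\varepsilon}\Big(H^{-20}+H^{-12}T^{-1}L^{11-\frac p2}\Big).$$

**Proof.** Use a region of type (I), with $Y=T$. Put $V=\min(T^{1/4},H^2)$ and $V'=H^2/L^2$. Then $V\le V'\le T^{1/2}$.

Case 2 of Proposition 3 supplies degree four until $1/\sigma$ reaches $V$. Case 3 supplies degree three until it reaches $V'$. By (4.1) and Lemma 3.2,
$$M_p(H,T)\ll H^\varepsilon V^{p-10}\Big(\frac{V'}V\Big)^{p-6}L^{\frac{3p}2-1}=H^{2p-12+\varepsilon}V^{-4}L^{11-\frac p2}.$$
This is the stated bound, since $L=1$ when $V=H^2$. $\blacksquare$

For the rest of this section and the next, we assume
$$n\in\{5,6\},\qquad20\le p\le n(n+1),\qquad\vartheta=\frac{p-20}{2n}.\tag{4.2}$$

**Proposition 4.** *Suppose that $1\ll U_2\ll U_1\ll U_0$ and $U_1\gg H^{14/3}$. Let $a(m)=w(|m|/H)$. Then the integral of $|S[a]|^p$ over $\Lambda\in\Omega$ and $x$, averaged over $|y|\le U_0$, $|u_1|\le U_1$ and $|u_2|\le U_2$, is*
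$$\ll H^{2p+\varepsilon}\big(H^{-20}+H^{-32/3}U_0^{-1}\big)\big(U_2^{-\vartheta}+H^{20-p}\big).\tag{4.3}$$

**Proof.** After enlarging the $U_j$ by bounded factors, we may assume that the hypotheses hold with constant $1$.

Consider a region of type (II) or (III) with $Y\ge U_1$. Put
$$V=\min(U_2^{1/n},H^2),\qquad Y_k=\min(Y^{1/k},H^2).$$
Then $V\le Y_4\le Y_3\le Y_2=H^2$. Use degrees $n,4,3,2$ in turn, until $1/\sigma$ reaches $V,Y_4,Y_3,H^2$ respectively. Since $d_n=p/2$, the mean value over this region is
$$\ll H^{2p+\varepsilon}V^{10-\frac p2}\cdot Y_4^{-4}Y_3^{-3}H^{-6}.$$
Here $V^{10-p/2}\le U_2^{-\vartheta}+H^{20-p}$, and
$$Y_4^{-4}Y_3^{-3}H^{-6}=\begin{cases}H^{-6}Y^{-2}&\text{if }Y\le H^6,\\ H^{-12}Y^{-1}&\text{if }H^6\le Y\le H^8,\\ H^{-20}&\text{if }Y\ge H^8.\end{cases}$$
As $Y\ge H^{14/3}$, this is at most $H^{-20}+H^{-32/3}Y^{-1}$.

Cover the range $|y|\le KU_1$ by a region of type (III) with $Y=KU_1$. Cover the rest of $|y|\le U_0$ by $O(\log H)$ regions of type (II). Each region has $Y\ll KU_0$ and enters the average with weight at most $K^{O(1)}Y/U_0$. Summing gives (4.3). $\blacksquare$

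## 5. A spacing problem: moments beyond the twentieth

**Theorem 2.** *Assume (4.2), with $p$ even. If $T\ge H^{10}$, then*
$$M_p(H,T)\ll H^{2p+\varepsilon}\Big(H^{-p}+H^{-32/3}T^{-1}+H^{-20}T^{-\frac\vartheta{1+\vartheta}}\Big).$$

The proof occupies this section. Write $\Lambda=g\mathbb Z^2$. Choose a compact set $G_1\subset SL_2(\mathbb R)$, invariant on the left under $SO(2)$, whose interior contains a representative of every lattice in $\Omega$.

Let $\mathcal T$ be the set of tuples $t=(t_1,\dots,t_p)\in(\mathbb Z^2)^p$ with
$$|t_k|\asymp H,\qquad\sum_k(-1)^kt_k=0.$$
We choose the constants here to include every vector for which $w(|gt_k|/H)\ne0$ for some $g\in G_1$. For a given tuple and $j\ge0$, put
$$c_j(g)=\frac1H\sum_{k=1}^p(-1)^k|gt_k|\,e^{-2ij\theta(gt_k)}.$$
On compact sets $c_j\ll1$. The real function $c_0$ and the moduli $|c_j|$ are functions on the hyperbolic plane $SO(2)\backslash SL_2(\mathbb R)$, on which Haar measure induces hyperbolic area.

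Poincaré disc coordinates centred at $g$ are given by $\zeta\mapsto h_\zeta g$, where
$$h_\zeta m=(1-|\zeta|^2)^{-1/2}(m+\zeta\bar m).$$
Expand $|1+\zeta e^{-2i\theta}|$ as a product of two binomial series. With $\beta_j=\binom{1/2}j$, we find that
$$c_0(h_\zeta g)=f_0(|\zeta|^2)c_0(g)+2\operatorname{Re}\sum_{j\ge1}f_j(|\zeta|^2)c_j(g)\zeta^j,\tag{5.1}$$
where
$$f_j(s)=(1-s)^{-1/2}\sum_{k\ge0}\beta_{j+k}\beta_ks^k.$$
The numbers $|\beta_j|$ are positive and decreasing. Hence $f_j(s)=\beta_j(1+O(s))$ and $f_j'(s)\ll|\beta_j|$ for $0\le s\le1/2$, uniformly in $j$. In particular, the gradient of $c_0$ at $g$ has size $\asymp|c_1(g)|$.

As a sequence in $j$, $c_j$ satisfies a linear recurrence of order $p$ whose characteristic roots have modulus one. Thus
$$|c_j|\le2^{pj}\max_{2\le i\le p+1}|c_i|\qquad(j\ge2).\tag{5.2}$$
This controls the tail of (5.1) for $|\zeta|\le r_0:=2^{-p-2}$.

Define
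$$Z_t(T)=\{g\in G_1:|c_0(g)|\le T^{-1},\ |c_1(g)|\le T^{-1/2}\}.$$

**Lemma 5.1.** *If $Z_t(T)$ is nonempty, there are $g\in G_1$ and powers of two $r\le1$ and $W\ll T$ such that*
$$Wr\gg T^{1/2},\qquad Wr^2\gg1,\qquad|c_j(g)|r^j\ll W^{-1}\quad(0\le j\le p+1),\tag{5.3}$$
*and*
$$|Z_t(T)|\ll(\log T)^2\,\frac{r^2W}T.\tag{5.4}$$

**Proof.** For $g\in Z_t(T)$, let $r(g)$ be the largest $r\le r_0$ for which
$$\max_{2\le j\le p+1}|c_j(g)|r^j\le|c_1(g)|r+T^{-1}.\tag{5.5}$$
Let $1/W(g)$ be the right side at $r=r(g)$. Then $r(g)\gg T^{-1/2}$ and $W(g)\le T$, and (5.3) holds with these values.

There are $O((\log T)^2)$ dyadic possibilities for $r(g)$ and $W(g)$. Choose $r$ and $W$ so that the set $Z'$ on which $r(g)\asymp r$ and $W(g)\asymp W$ is nonempty and has measure $\gg|Z_t(T)|(\log T)^{-2}$.

We first show that $Z'$ is covered by $O(1)$ discs of radius $r$. This is clear if $r\gg1$, so suppose that $r$ is smaller than a suitable constant. Then equality holds in (5.5) at $r(g)$, for each $g\in Z'$.

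Let $A$ be a large constant, and consider the radii $\rho=A^kr(g)$ with $1\le k\le3p^2+1$. At each of them,
$$\max_{2\le j\le p+1}|c_j|\rho^j\ge A\big(|c_1|\rho+|c_0|\big).$$
The ratio of any two nonzero terms $|c_i|\rho^i$ and $|c_j|\rho^j$, with $i\ne j$, lies in $[1/A,A]$ for at most three values of $k$. At one of these radii, therefore, a single term with $j\ge2$ exceeds all the others of index at most $p+1$ by a factor $A$.

By (5.1) and (5.2), on the circle $|\zeta|=\rho$ the gradient of $c_0(h_\zeta g)$ equals that of $2\operatorname{Re}(\beta_jc_j\zeta^j)$, with relative error $O(A^{-1}+\rho)$. It does not vanish there, and its winding number is $1-j\ne0$. The circle thus encloses a whole connected component of the critical set of $c_0$.

That critical set has $O_p(1)$ components. To see this, use one global disc coordinate $\zeta$, and introduce the $p+1$ quantities $|t_k+\zeta\bar t_k|$ and $\sqrt{1-|\zeta|^2}$ as new variables. The critical set is then described by polynomial equations and inequalities whose number and degrees are bounded in terms of $p$. The Milnor–Thom bound [M] applies. Choose a point in each component. Every point of $Z'$ lies within $O(r)$ of a chosen point, which proves the covering assertion.

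Next, fix $g\in Z'$ and a small constant $c>0$. We claim that $Z_t(T)$ meets the disc $|\zeta|\le cr$ about $g$ in measure $O(r^2W/T)$.

If $|c_1(g)|r(g)\le1/T$, then $W\asymp T$ and the claim is trivial. Otherwise $|c_1(g)|\asymp1/(Wr)$. By (5.1), (5.2) and (5.5), the derivative of $c_0(h_\zeta g)$ in a fixed direction is then $\gg1/(Wr)$ throughout the disc. Each segment in that direction meets the set $|c_0|\le1/T$ in length $O(Wr/T)$, and the claim follows.

Since $O(1)$ such discs, with centres in $Z'$, cover $Z'$, we obtain (5.4). $\blacksquare$

**Lemma 5.2.** *Let $r\le1$, $Wr^2\gg1$ and $0<\lambda\le1$, and suppose that $(Wr)^\lambda\gg H^{14/3}$. The number of $t\in\mathcal T$ for which some $g\in G_1$ satisfies $|c_j(g)|r^j\ll1/W$ for all $0\le j\le p+1$ is*
$$\ll r^{-2\lambda}H^{2p+\varepsilon}\big(H^{-20}+H^{-32/3}W^{-\lambda}\big)\big((Wr^2)^{-\lambda\vartheta}+H^{20-p}\big).$$

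**Proof.** Since $c_j(g)\ll1$, we have $|c_j(g)|r^{\lambda j}\ll W^{-\lambda}$ for $j\le p+1$. By (5.1) and (5.2), it follows that $c_0\ll W^{-\lambda}$ on a disc about $g$ of radius $cr^\lambda$, where $c>0$ is a small constant.

Now apply (5.1) at any point $g'$ of a smaller concentric disc, and take Fourier coefficients on a circle about $g'$ of radius $\asymp r^\lambda$. This gives
$$c_j(g')\ll U_j^{-1},\qquad U_j=(Wr^j)^\lambda\qquad(j=0,1,2).\tag{5.6}$$
Thus each tuple being counted satisfies (5.6) on a set of measure $\gg r^{2\lambda}$, contained in a fixed compact set $G_2$.

Choose a new weight $w\ge0$ with $w(|g't_k|/H)\ge1$ for all $t\in\mathcal T$ and $g'\in G_2$, and put $a(m)=w(|m|/H)$. Expand $|S[a]|^p$ for the lattice $g'\mathbb Z^2$, and integrate in $x$. The result is a sum with nonnegative coefficients, in which $t$ occurs with phase
$$yc_0+\operatorname{Re}(u_1c_1+u_2c_2).$$
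Integrate against a product of tent functions in the five real variables, supported in a small multiple of the region $|y|\le U_0$, $|u_j|\le U_j$. Its Fourier transform is nonnegative. Hence the number of tuples satisfying (5.6) at $g'$ is at most a constant times the mean of $|S[a]|^p$ over $x$ and this region.

Integrating over $g'\in G_2$ and applying Proposition 4 proves the lemma. $\blacksquare$

**Proof of Theorem 2.** Insert smooth majorants in $y/T$ and in $g$, the latter supported in $G_1$ and invariant on the left under $SO(2)$. Expand $|S|^p$ and integrate in $x$. We obtain a sum over $t\in\mathcal T$ of oscillatory integrals with phase $yc_0(g)$ and uniformly smooth amplitudes.

Put $T_1=TH^{-\varepsilon}$. Use a smooth function of $T_1|c_1|^2$ to separate the part where $|c_1|\le T_1^{-1/2}$. In the other part $|c_1|\gg T_1^{-1/2}$, so each integration by parts in $g$ gains a factor $O(T_1/T)=O(H^{-\varepsilon})$. That part is negligible. In the first part, the $y$-integral is negligible unless $|c_0|\le1/T_1$. Hence
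$$M_p(H,T)\ll1+\sum_{t\in\mathcal T}|Z_t(T_1)|.\tag{5.7}$$

Apply Lemma 5.1 with $T_1$, and group the tuples according to $(r,W)$. There are $O((\log T)^2)$ groups. By Lemma 5.2, each contributes at most $H^{2p+\varepsilon}$ times
$$\frac WT\,r^{2-2\lambda}\big(H^{-20}+H^{-32/3}W^{-\lambda}\big)\big((Wr^2)^{-\lambda\vartheta}+H^{20-p}\big),\tag{5.8}$$
for any admissible $\lambda$.

Put $W_0=H^{28/3}$. The choice $\lambda=1$ is admissible, because $Wr\gg T_1^{1/2}\ge H^{14/3}$. If $W>W_0$, the choice $W^\lambda=W_0$ is also admissible, because $Wr\gg W^{1/2}$.

If $W\le W_0$, take $\lambda=1$. Then (5.8) is $O(H^{-32/3}/T)$.

Suppose that $W>W_0$. For either choice of $\lambda$, the first bracket in (5.8) is $O(H^{-20})$, and the term $H^{20-p}$ contributes $O(H^{-p})$. Write $r^2\asymp W^{-b}$ with $0\le b\le1$, and put $b_0=\vartheta/(1+\vartheta)$. It remains to bound
$$Q=r^{2-2\lambda}(Wr^2)^{-\lambda\vartheta}.$$

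If $b\le b_0$, take $\lambda=1$. Then $Q\ll W^{-(1-b)\vartheta}\le W^{-b_0}$.

If $b>b_0$, take $W^\lambda=W_0$. Then
$$Q\asymp(W_0/W)^b\,W_0^{-(1-b)\vartheta}.$$
The logarithm of the right side is an affine function of $b$. The right side equals $W^{-b_0}$ at $b=b_0$ and $W_0/W$ at $b=1$.

In both cases $Q\ll W^{-b_0}+W_0/W$. Since $W\ll T$ and $b_0<1$,
$$\frac WTH^{-20}Q\ll H^{-20}T^{-b_0}+H^{-32/3}T^{-1}.$$
This completes the proof. $\blacksquare$

## 6. Applications to the circle problem

We now prove the two theorems of the Introduction. It is enough to consider $\Lambda$ in a compact, rotation-invariant set $\Omega$. Let $X$ be a large power of two, let $X\le R\le2X$, and put $\delta=X^{-1/2}$.

Choose a smooth radial function $\varphi\ge0$, supported in the unit disc, with integral $1$. The indicator of the disc of radius $R$ lies between the convolutions of $\delta^{-2}\varphi(\cdot/\delta)$ with the indicators of the discs of radii $R-\delta$ and $R+\delta$. By Poisson summation, the smoothed count with radius $R'$ and centre $c$ equals
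$$\pi R'^2+\sum_{0\ne m\in\Lambda^*}\frac{R'}{|m|}J_1(2\pi R'|m|)\,\widehat\varphi(\delta m)\,e(c\cdot m).$$
Insert $J_1(z)=\sqrt{2/(\pi z)}\cos(z-3\pi/4)+O(z^{-3/2})$ and a smooth dyadic partition of unity. Since $\Lambda^*$ is a rotation of $\Lambda$, we get
$$P(R,\Lambda)\ll X^{1/2}\Big(1+\sum_\pm\sum_HH^{-3/2}\sup_x\big|S(\Lambda,x,(R\pm\delta)H)\big|\Big).\tag{6.1}$$
Here $H$ runs over the powers of two in $[1,X^{1/2+\varepsilon}]$. The weights $w$ are independent of $R$ and $\Lambda$, and lie in a bounded subset of $C_c^\infty(0,\infty)$.

Put $T=XH$. For even $p$, the function $S^{p/2}$ is a trigonometric polynomial in $x$ with $O(H^2)$ terms. Therefore
$$\sup_x|S|^p\ll H^2\int|S|^p\,dx.\tag{6.2}$$

**Proof of Theorem 4.** The terms with $H\le X^\varepsilon$ contribute $O(X^{1/2+\varepsilon})$ to (6.1), since $S\ll H^2$. For the other terms, apply Theorem 1 with $p=28$. As $TL^3\ge H^4$,
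$$H^2M_{28}(H,T)\ll H^{58+\varepsilon}\big(H^{-20}+H^{-12}T^{-1}L^{-3}\big)\ll H^{42+\varepsilon}.$$
Now $42=28\cdot\frac32$. By (6.1), (6.2) and Minkowski's inequality,
$$\int_\Omega\int_X^{2X}P(R,\Lambda)^{28}\,dR\,d\Lambda\ll X^{15+\varepsilon}.$$
The inner integral therefore exceeds $X^{15+2\varepsilon}$ only on a set of lattices of measure $O(X^{-\varepsilon})$. These measures are summable over powers of two, and the Borel–Cantelli lemma completes the proof. $\blacksquare$

**Proof of Theorem 3.** Let $S^*(\Lambda)$ be the supremum of $|S(\Lambda,x,y)|$ over all $x$ and $T/2\le y\le4T$. We have
$$\sup_y|S|^p\ll\frac1T\int|S|^p\,dy+\int|S|^{p-1}|\partial_yS|\,dy,$$
and $\partial_yS$ is a sum of the same form as $S$. So, by (6.2) and Hölder's inequality, a bound $M_p(H,T)\ll H^{2p-E+\varepsilon}$ implies
$$H^{-3/2}\|S^*\|_{L^p(\Omega)}\ll H^{\frac12+\frac{s+3-E}p+\varepsilon},\qquad\text{where }X=H^s.\tag{6.3}$$
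We will show that, for each $H$ and a suitable even $p\le42$, the left side is $O(X^{1/78+\varepsilon})$. By (6.3), a sufficient condition is
$$E\ge s+3+\frac{p(39-s)}{78}.\tag{6.4}$$

If $s\ge39$, the trivial bound $S^*\ll H^2$ suffices.

If $s\le9$, use Theorem 1 with $p=20$. Its first term has $E=20$, which satisfies (6.4). Its second term contributes $O(L^{1/20}H^\varepsilon)$ to the left side of (6.3). This is $O(X^{1/120+\varepsilon})$, because $H\le X^{1/2+\varepsilon}$.

If $9\le s\le39$, then $T=H^{s+1}\ge H^{10}$, and we use Theorem 2. Its three terms satisfy (6.4) when, respectively,
$$78(s+3)\le p(39+s),\qquad p(39-s)\le676,\qquad\frac{2n(s+1)}{p-20+2n}+\frac{p(39-s)}{78}\le18.\tag{6.5}$$
These inequalities are linear in $s$. They hold at both endpoints of each interval in the table below, and hence throughout that interval.

| Range of $s$ | $p$ | $n$ |
|---|---|---|
| $[9,11]$ | 22 | 5 |
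| $[11,13]$ | 24 | 5 |
| $[13,15]$ | 26 | 5 |
| $[15,17]$ | 28 | 5 |
| $[17,39/2]$ | 30 | 5 |
| $[39/2,21]$ | 34 | 6 |
| $[21,27]$ | 36 | 6 |
| $[27,39]$ | 42 | 6 |

Summing over $H$ in (6.1), and bounding $L^1$ norms by $L^p$ norms, we obtain
$$\int_\Omega\sup_{X\le R\le2X}P(R,\Lambda)\,d\Lambda\ll X^{\frac12+\frac1{78}+\varepsilon}=X^{\frac{20}{39}+\varepsilon}.$$
The Borel–Cantelli lemma again completes the proof. $\blacksquare$

**Remarks.**

**(i)** The exponent $15$ in Theorem 4 is best possible for every lattice. Taking a single Fourier coefficient in the centre gives $P(R,\Lambda)\ge R|J_1(2\pi R|m|)|/|m|$ for each nonzero $m\in\Lambda^*$. This is $\gg R^{1/2}$ for a positive proportion of $R$.

**(ii)** The proof of Theorem 3 gives the conjectured bound $R^{1/2+\varepsilon}$ for the contribution of the frequencies $R^{1/7}\le H\le R^{1/3}$. The loss of $1/78$ comes from smaller frequencies.

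**(iii)** Suppose one could bound the sum in (5.7) by $H^\varepsilon(H^p+H^{2p-2}T^{-2})$ for every even $p$. Choosing $p$ with $T^2\le H^p\le T^2H^4$ would then give Hardy's conjecture for almost every lattice and almost every centre. We have not proved such a bound.
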